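\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{maincorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{mainremark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Enc}{\operatorname{Enc}}

\title{Polynomial Feistel Ciphers and\\ $t$-wise Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
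\maketitle

\begin{abstract}
\noindent
We prove that the Feistel cipher on $\F_q^2$ with a fixed round polynomial of low degree and independent round keys is almost $t$-wise independent after about $4t$ rounds, uniformly for all $t\le q^2-2$. About $2t$ rounds are necessary. The result holds for the cube in characteristic~$2$ and for every nonlinear polynomial of degree less than the characteristic, so it covers the Feistel version of MiMC. We deduce it from a spectral estimate that does not depend on~$t$.

\medskip
\noindent\textbf{MSC 2020: Primary 94A60; Secondary 14G15, 20B25, 60J10}
\end{abstract}

\tableofcontents
\bigskip

\addcontentsline{toc}{section}{Introduction}
\noindent
Feistel networks are among the oldest ways to build a block cipher. The classical results on their security, beginning with Luby and Rackoff~\cite{LR}, treat the round functions as secret and random. In an actual cipher the round function is fixed and public, and randomness enters only through the addition of a key. A standard choice is a polynomial of low degree over a finite field. The cube was proposed by Nyberg and Knudsen~\cite{NK}, and it is the round function of the cipher PURE~\cite{JK} and of the Feistel version of MiMC~\cite{MiMC}. We determine, up to a factor of two, how many rounds such a cipher needs before its values at any $t$ inputs look like those of a random permutation.

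Let $\F_q$ be a finite field of characteristic $p$, and fix $f\in\F_q[x]$ of degree~$d$. The round with key $k\in\F_q$ is the permutation
\[
  R_k(u,v)=\big(v,\;u+f(v+k)\big)
\]
of $\F_q^2$. The cipher with $r$ rounds is the random permutation $\Enc_r=R_{k_r}\circ\dots\circ R_{k_1}$, where $k_1,\dots,k_r$ are independent and uniform. Round constants can be absorbed into the keys.

Write $\Omega_t$ for the set of $t$-tuples of distinct points of $\F_q^2$. A random permutation $g$ is \emph{$\varepsilon$-almost $t$-wise independent} if, for every $x\in\Omega_t$, the law of $g(x)$ is within total variation distance $\varepsilon$ of the uniform law on~$\Omega_t$.

We assume throughout that
\begin{equation}\tag{$*$}\label{hyp}
  2\le d<p,\qquad\text{or}\qquad p=2\ \text{ and }\ f=x^3 .
\end{equation}
Put $C=2d+16$ if $3\le d<p$, and $C=800$ in the remaining cases.

\begin{maintheorem}[Independence of Polynomial Feistel Ciphers]
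For all $r\ge1$ and all $1\le t\le q^2-2$, the cipher $\Enc_r$ is $\varepsilon$-almost $t$-wise independent with
\[
  \varepsilon=\frac12\,q^{t}\Big(\frac{C}{\sqrt q}\Big)^{\lfloor (r-1)/2\rfloor}.
\]
In particular, if $q>C^2$, a given error $0<\varepsilon<1$ is reached as soon as
\[
  r\;\ge\;3+4\,\frac{t\log q+\log(1/\varepsilon)}{\log q-2\log C}.
\]
\end{maintheorem}

For fixed $d$ and $\varepsilon$ and for $q\to\infty$, this is $(4+o(1))t+3$ rounds, uniformly in~$t$. Counting keys shows that $(2-o(1))t$ rounds are necessary. The restriction $t\le q^2-2$ is also necessary, since the sign of $\Enc_r$ does not depend on the keys when $q>2$.

\begin{mainremark}
The constants are small enough to be useful at practical sizes. With $f=x^3$ and $q=2^{129}$, a cipher of $164$ rounds is $2^{-128}$-almost $33$-wise independent. With $f=x^5$ and a prime $q>2^{253}$, a cipher of $220$ rounds is $2^{-128}$-almost $51$-wise independent.
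\end{mainremark}

The study of $t$-wise independence for concrete ciphers with independent round keys was begun by Liu, Tessaro, and Vaikuntanathan~\cite{LTV}. They proved pairwise independence for substitution-permutation networks with fixed S-boxes. For larger $t$ they showed that key-alternating ciphers with $t+o(t)$ rounds work for most choices of the round permutations. This left open the problem of going beyond $t=2$ for a concrete cipher with a fixed S-box. Our theorem solves that problem for the Feistel ciphers above, for every possible $t$ and with the optimal order of rounds. It does not apply to AES; see Section~\ref{ssec:limits}.

The other published results for large $t$ that we know of need either more randomness in a round or many more rounds. Liu, Pelecanos, Tessaro, and Vaikuntanathan~\cite{LPTV} treat networks whose S-boxes are secret and random. For the cipher that alternates key addition with inversion in the field, the number of rounds in~\cite{INV} is a power of the field size. Random reversible circuits, introduced in this context by Gowers~\cite{Gow}, have a spectral gap independent of~$t$ by~\cite{CHH}, but their gates are chosen at random. Families designed for the purpose, with key length of optimal order, follow from work of Kassabov~\cite{Kas} and of Kaplan, Naor, and Reingold~\cite{KNR}.

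The largest value of $t$ gives a statement about the whole permutation.

\begin{maincorollary}[The Full Codebook]
Fix $d$ and $\varepsilon>0$, and let $q\to\infty$. After an even number $(4+o(1))q^2$ of rounds, the cipher is $\varepsilon$-close to a uniformly random even permutation of $\F_q^2$. Every even permutation of $\F_q^2$ is a composition of $(8+o(1))q^2$ rounds.
\end{maincorollary}

The proof of the theorem has three parts. First, Weil's bound shows that the average over one round key is close to the projection onto the invariants of an abelian group of shears. Second, we show that the groups belonging to two or three consecutive rounds generate a group containing $\Alt(\F_q^2)$. This step uses the classification of finite simple groups. Third, we bound the angle between the invariants of two one-parameter groups of polynomial automorphisms of~$\A^n$, in terms of their degrees alone. Since $n$ plays no role, the bound applies to the action on $t$-tuples for every~$t$.

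Angles between spaces of invariants are a standard tool for property~(T), developed in~\cite{DJ,EJ}. The work closest to ours is that of Caprace and Kassabov~\cite{CK}, who used them to obtain expanders for alternating groups from polynomial automorphisms in at least three variables. There each pair of one-parameter groups generates a nilpotent group. This fails in the plane, and we argue geometrically instead. We realize the orbits of the two groups as rational curves on a surface and apply the Hodge index theorem. The surface is an analogue of a Deligne--Lusztig surface~\cite{DL}, and the use of the index theorem follows the proof of the Riemann hypothesis for curves in~\cite{MT,Gro}.

Section~\ref{sec:prelim} collects facts on projections, character sums, and surfaces. The estimate for angles is proved in Section~\ref{sec:flows}, and Section~\ref{sec:groups} treats the groups attached to consecutive rounds. The theorem is proved in Section~\ref{sec:main}. Section~\ref{sec:appl} contains the corollary, a version for adaptive queries, and lower bounds.

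\section{Preliminaries}\label{sec:prelim}

\subsection{Averaging operators}

For a finite set $X$, let $\ell^2_0(X)\subset\ell^2(X)$ be the orthogonal complement of the constants. A permutation $g$ of $X$ acts unitarily by $g\delta_x=\delta_{g(x)}$. If a finite group $G$ acts on $X$, then
\[
  P_G=\frac1{|G|}\sum_{g\in G}g
\]
is the orthogonal projection onto the $G$-invariant functions. We use two identities without comment. If $G'\subset G$, then $P_GP_{G'}=P_{G'}P_G=P_G$. If $G$ normalizes $G'$, then $P_GP_{G'}=P_{G'}P_G=P_{GG'}$.

The next lemma is a variant of the criteria in~\cite{DJ,EJ}. The operator inequality in its proof goes back to~\cite{FNW}.

\begin{lemma}\label{la:four}
Let $P_1,\dots,P_4$ be orthogonal projections on a finite dimensional Hilbert space. Let $P_{ij}$ be the projection onto the intersection of the images of $P_i$ and $P_j$, and $\Pi$ the projection onto the intersection of all four images. If $\|P_iP_j-P_{ij}\|\le\theta$ for all $i\ne j$, then
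\[
  \|P_1P_2P_3P_4-\Pi\|\le6\theta .
\]
\end{lemma}

\begin{proof}
The operator in question is $P_1P_2P_3P_4(1-\Pi)$, which has norm at most~$1$. So we may assume that $\theta<1/6$. Put $Q_i=1-P_i$.

Fix $i\ne j$. By Jordan's lemma on two projections, the space is an orthogonal sum of lines and planes that are stable under $P_i$ and $P_j$. On each plane, the two operators project onto distinct lines, and the cosine $c$ of their angle is at most~$\theta$. There the commutator of $P_i$ and $P_j$ has norm $c\sqrt{1-c^2}$, and $Q_i+Q_j$ has eigenvalues $1\pm c$. On each line the commutator vanishes, and $Q_i+Q_j$ is $0$, $1$, or~$2$. Hence $\|[P_i,P_j]\|\le\theta$ and $(Q_i+Q_j)^2\ge(1-\theta)(Q_i+Q_j)$. The latter says that
\[
  Q_iQ_j+Q_jQ_i\ge-\theta\,(Q_i+Q_j).
\]
For $\Delta=\sum Q_i$ we obtain $\Delta^2\ge(1-3\theta)\Delta$. Thus $\Delta\ge\frac12$ on $(\ker\Delta)^\perp$, which is the image of $1-\Pi$.

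Let $\xi$ be a unit vector and $\zeta=P_1P_2P_3P_4(1-\Pi)\xi$. Moving $Q_j$ past $P_1,\dots,P_{j-1}$ gives $\|Q_j\zeta\|\le(j-1)\theta$. As $\Pi\zeta=0$, we conclude that
$\frac12\|\zeta\|^2\le\sum_j\|Q_j\zeta\|^2\le14\theta^2$.
\end{proof}

\subsection{Character sums}

Let $\Tr\colon\F_q\to\F_p$ be the trace and $\psi(x)=\exp(2\pi i\Tr(x)/p)$. We need two cases of Weil's bound~\cite{Weil,MM}. If $g\in\F_q[x]$ has positive degree prime to $p$, then
\begin{equation}\label{eq:weil1}
  \Big|\sum_{x\in\F_q}\psi(g(x))\Big|\le(\deg g-1)\sqrt q .
\end{equation}
If $p=2$ and $(a,b)\in\F_q^2$ is nonzero, then
\begin{equation}\label{eq:weil2}
  \Big|\sum_{x\in\F_q^\times}\psi(ax+bx^{-3})\Big|\le4\sqrt q .
\end{equation}

\subsection{The Hodge index theorem}

\begin{lemma}\label{la:hodge}
Let $S$ be a connected, smooth, separated surface of finite type over an algebraically closed field. Let $Z_1,Z_2$ be real linear combinations of complete curves in~$S$. If $Z_1^2>0$ and $Z_1\cdot Z_2=0$, then $Z_2^2\le0$.
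\end{lemma}

\begin{proof}
By Nagata's compactification theorem and resolution of surface singularities~\cite{Lip}, $S$ is an open subset of a smooth complete surface. Such a surface is projective. Intersection numbers of complete curves in $S$ are unchanged by this embedding. The claim is now the Hodge index theorem, by which the intersection form on numerical classes has exactly one positive eigenvalue~\cite[V.1.9]{Har}.
\end{proof}

\section{Pairs of Polynomial Flows}\label{sec:flows}

\begin{definition}
Let $\delta,e\ge1$ be integers. A \emph{flow of type $(\delta,e)$} on $\A^n$ is a map $(s,z)\mapsto\alpha(s)z$ given by $n$ polynomials over $\F_q$, of degree at most $e$ in $s$ and of total degree at most $\delta$ in $z=(z_1,\dots,z_n)$, such that $\alpha(0)z=z$ and $\alpha(s+s')z=\alpha(s)\alpha(s')z$ hold as polynomial identities.
\end{definition}

The group $\alpha(\F_q)$ permutes $\F_q^n$, and we write $P_\alpha$ for the corresponding projection. For two flows, $P_{\alpha,\beta}$ is the projection onto the functions that are invariant under both $\alpha(\F_q)$ and $\beta(\F_q)$.

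\begin{proposition}\label{prop:angle}
Let $\alpha$ and $\beta$ be flows on $\A^n$ of types $(\delta,e)$ and $(\delta',e')$. On $\ell^2(\F_q^n)$ we have
\[
  \|P_\alpha P_\beta-P_{\alpha,\beta}\|\le(1+\delta\delta')\sqrt{ee'/q}.
\]
\end{proposition}

We first make a reduction. Add two coordinates to $\A^n$. Let $\alpha(s)$ add $s$ to the first of them and fix the second, and let $\beta(s)$ add $s$ to the second and fix the first. The types do not change. The functions that do not depend on the new coordinates form a subrepresentation isomorphic to $\ell^2(\F_q^n)$, so it suffices to prove the proposition for the new flows. We may therefore assume that $\alpha(c)$ and $\beta(c)$ have no fixed point in $\A^n(\overline{\F}_q)$ for $c\neq0$.

Put
\[
  a=e(1+\delta\delta'),\qquad b=e'(1+\delta\delta').
\]
All varieties in this section are over $\overline{\F}_q$. An \emph{$\alpha$-orbit} is an orbit of $\alpha(\F_q)$ on $\F_q^n$. It has $q$ elements.

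\subsection{A surface attached to two flows}

Let $F\colon\A^n\to\A^n$ raise every coordinate to the $q$-th power. Then $F(\alpha(s)z)=\alpha(s^q)F(z)$, and likewise for~$\beta$. Consider
\[
  \Sigma=\big\{(z,x,y)\in\A^n\times\A^2:\;F(z)=\beta(y)\alpha(x)z\big\}.
\]
The differential of $F$ is zero, and $\beta(y)\alpha(x)$ is an automorphism of~$\A^n$. By the Jacobian criterion, the projection $(x,y)\colon\Sigma\to\A^2$ is \'etale. Its fiber over the origin is~$\F_q^n$.

\begin{lemma}\label{la:surface}
There is a smooth separated surface $S\supset\Sigma$ of finite type, possibly disconnected, that contains curves $C_A\cong\PP^1$ and $C'_B\cong\PP^1$, indexed by the $\alpha$-orbits $A$ and the $\beta$-orbits $B$, with the following properties. The $C_A$ are pairwise disjoint, the $C'_B$ are pairwise disjoint, and
\[
  C_A\cdot C_A=-aq,\qquad C'_B\cdot C'_B=-b,\qquad C_A\cdot C'_B=|A\cap B|.
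\]
\end{lemma}

\begin{proof}
We complete the curves that lie over each of the two coordinate axes, and then glue.

\emph{The axis $y=0$.} Put $\gamma(s,y)=\alpha(-s)\beta(y)\alpha(s)$. The coordinates of $\gamma(s,y)w$ have degree at most $e+\delta\delta'e=a$ in~$s$. Since $\gamma(s,0)$ is the identity, every monomial in $\gamma(s,y)w-w$ is divisible by~$y$.

Pull $\Sigma$ back along the Artin--Schreier cover $x=s^q-s$, and substitute $z=\alpha(s)w$. The equation of $\Sigma$ becomes $\alpha(s^q)F(w)=\beta(y)\alpha(s^q)w$, that is,
\begin{equation}\label{eq:chart}
  F(w)=\gamma(s^q,y)\,w .
\end{equation}
An element $c$ of the covering group $\F_q$ acts by
\begin{equation}\label{eq:deck}
  (w,s,y)\longmapsto(\alpha(-c)w,\;s+c,\;y).
\end{equation}

Let $\mathcal L$ be the total space of the line bundle $\mathcal O(-aq)$ on $\PP^1$. It has the two charts $(s,y)$ and $(\sigma,\eta)=(s^{-1},s^{aq}y)$. For $i\le a$ and $j\ge1$, the monomial $s^{qi}y^j=\sigma^{q(aj-i)}\eta^j$ is regular on both. So $\gamma(s^q,y)$ extends to a family of polynomial maps of $\A^n$ parametrized by~$\mathcal L$. The same holds for its inverse $\gamma(s^q,-y)$. Hence the extended family consists of automorphisms, and it is the identity along the zero section. It follows that \eqref{eq:chart} defines a closed subscheme $\widetilde\Sigma\subset\A^n\times\mathcal L$ that is \'etale over~$\mathcal L$.

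Over the zero section, \eqref{eq:chart} reads $F(w)=w$. The preimage of the zero section is therefore the disjoint union of the curves $\{w\}\times\PP^1$ with $w\in\F_q^n$. By \'etaleness, each has normal bundle $\mathcal O(-aq)$.

The action \eqref{eq:deck} extends to $\A^n\times\mathcal L$, because near $\sigma=0$ it sends $(\sigma,\eta)$ to
\[
  \big(\sigma/(1+c\sigma),\;(1+c\sigma)^{aq}\eta\big).
\]
It preserves $\widetilde\Sigma$, which is reduced and in which the locus $s\neq\infty$ is dense. It is free, because $\alpha(-c)$ has no fixed points for $c\ne0$. As $\widetilde\Sigma$ is quasi-projective, the quotient $S_\alpha=\widetilde\Sigma/\F_q$ is a smooth quasi-projective surface, and the quotient map is \'etale. The curves $\{w\}\times\PP^1$ are permuted freely. Their images are thus disjoint curves $C_A\cong\PP^1$ of self-intersection $-aq$, one for each $\alpha$-orbit~$A$. The functions $x=s^q-s$ and $y=\sigma^{aq}\eta$ define a morphism $S_\alpha\to\PP^1\times\A^1$, and the preimage of $\A^2$ is~$\Sigma$.

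\emph{The axis $x=0$.} Now put $y=s^q-s$ and $z=\beta(s)w$. The equation of $\Sigma$ becomes $\beta(s^q)F(w)=\beta(s^q-s)\alpha(x)\beta(s)w$, that is,
\[
  F(w)=\beta(-s)\alpha(x)\beta(s)\,w .
\]
This has the shape of \eqref{eq:chart}, with $s$ in place of~$s^q$. The same argument, with the bundle $\mathcal O(-b)$, gives a smooth quasi-projective surface $S_\beta$ with disjoint curves $C'_B\cong\PP^1$ of self-intersection~$-b$. It also gives a morphism $(x,y)\colon S_\beta\to\A^1\times\PP^1$ under which the preimage of $\A^2$ is~$\Sigma$.

\emph{Gluing.} Let $S$ be obtained by gluing $S_\alpha$ and $S_\beta$ along~$\Sigma$. It maps to $\PP^1\times\PP^1\setminus\{(\infty,\infty)\}$. The open sets $\PP^1\times\A^1$ and $\A^1\times\PP^1$ cover the target, and their preimages are $S_\alpha$ and~$S_\beta$. So this morphism is separated, and hence so is~$S$.

The curve $C_A$ lies over $y=0$ and $C'_B$ lies over $x=0$. They can meet only in the fiber $\F_q^n$ over the origin. For $w\in A$, the points of $C_A$ in this fiber are the $\alpha(s)w$ with $s^q=s$, which are the points of~$A$. Likewise $C'_B$ meets the fiber in~$B$. The intersections are transverse, because $\Sigma\to\A^2$ is \'etale and the axes are transverse.
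\end{proof}

\subsection{The estimate for angles}

\begin{proof}[Proof of Proposition~\ref{prop:angle}]
It suffices to work on $\ell^2(X)$, where $X\subset\F_q^n$ is an orbit of the group generated by $\alpha(\F_q)$ and $\beta(\F_q)$. There $P_{\alpha,\beta}$ is the projection onto the constants. Let $J$ be the matrix $(|A\cap B|)$, where $A$ and $B$ run through the $\alpha$-orbits and $\beta$-orbits in~$X$. Its row and column sums are~$q$. So its largest singular value is $q$, and constant vectors are singular vectors for it.

The functions $q^{-1/2}\mathbf 1_A$ and $q^{-1/2}\mathbf 1_B$ are orthonormal bases of the images of $P_\alpha$ and $P_\beta$, and the matrix of their inner products is $J/q$. Therefore $\|P_\alpha P_\beta-P_{\alpha,\beta}\|$ is the second singular value of~$J/q$. We have to show that it is at most $\sqrt{ab/q}$.

Suppose that $J$ has two singular values $\mu_1\ge\mu_2>\sqrt{abq}$. Choose real orthonormal vectors $\xi_1,\xi_2$ and real orthonormal vectors $\zeta_1,\zeta_2$ with $J\zeta_i=\mu_i\xi_i$. On the surface of Lemma~\ref{la:surface}, put
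\[
  Z_i=\frac1{\sqrt{aq}}\sum_{A\subset X}\xi_i(A)\,C_A+\frac1{\sqrt b}\sum_{B\subset X}\zeta_i(B)\,C'_B .
\]
Since $X$ is a single orbit, the union of these curves is connected, so it lies in one component of~$S$. We compute
\[
  Z_1\cdot Z_2=0,\qquad Z_i^2=-2+\frac{2\mu_i}{\sqrt{abq}}>0\quad(i=1,2).
\]
This contradicts Lemma~\ref{la:hodge}.
\end{proof}

From now on we fix $1\le t\le q^2-2$. Permutations of $\F_q^2$ act diagonally on $\Omega_t$, and $\|\cdot\|_0$ denotes the operator norm on $\ell^2_0(\Omega_t)$.

\begin{corollary}\label{cor:four}
Let $\varphi_1,\dots,\varphi_4$ be flows on $\A^2$ of types $(\delta_i,e_i)$. Suppose that the group generated by the $\varphi_i(\F_q)$ contains $\Alt(\F_q^2)$. Then
\[
  \|P_{\varphi_1}P_{\varphi_2}P_{\varphi_3}P_{\varphi_4}\|_0\le\frac6{\sqrt q}\,\max_{i<j}\,(1+\delta_i\delta_j)\sqrt{e_ie_j}.
\]
\end{corollary}

\begin{proof}
The diagonal action of $\varphi_i$ on $\A^{2t}$ is a flow of the same type. Apply Proposition~\ref{prop:angle}, restrict to the invariant subset $\Omega_t\subset\F_q^{2t}$, and apply Lemma~\ref{la:four}. The alternating group is transitive on $\Omega_t$, so $\Pi$ is the projection onto the constants.
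\end{proof}

\section{The Groups Attached to Consecutive Rounds}\label{sec:groups}

\subsection{A criterion for the alternating group}

Let $T$ be the group of translations of~$\F_q^2$. Its normalizer in $\Sym(\F_q^2)$ is the group of $\F_p$-affine bijections. Arguments of the following kind are common in the study of groups generated by round functions; see~\cite{CDS}.

\begin{proposition}\label{prop:alt}
Let $q>11$. Suppose that a group $K\subset\Sym(\F_q^2)$ contains a nontrivial translation, a group $L$ of $\F_p$-linear maps that is transitive on the nonzero vectors, and a permutation that is not $\F_p$-affine. Then $K$ contains $\Alt(\F_q^2)$.
\end{proposition}

\begin{proof}
Conjugating the translation by $L$ shows that $T\subset K$. Hence $K$ is doubly transitive. By Burnside's theorem, it has a transitive normal subgroup $V$ that is either elementary abelian and regular, or nonabelian and simple.

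In the first case the $p$-group $T$ acts on the $p$-group $V$ by conjugation, so it centralizes a nontrivial element of~$V$. A regular abelian group is its own centralizer, so $V\cap T\ne1$. This intersection is normalized by $L$, which forces $V=T$. Then $K$ normalizes $T$ and consists of affine maps, contrary to the assumption.

In the second case $V$ has a subgroup of index~$q^2$. Guralnick~\cite{Gur} showed, using the classification of finite simple groups, that if a nonabelian simple group has a subgroup of prime power index $m>1$, then either the group is $\Alt(m)$, or $m\in\{11,23,27\}$, or $m=(\ell^n-1)/(\ell-1)$ for a prime power $\ell$ and some $n\ge2$. Here $m=q^2$ is a square, which excludes the second possibility. Consider the third. If $n=2$, then $(q-1)(q+1)$ is a prime power, so $q\le3$. If $n\ge3$, then by Ljunggren~\cite{Lju} the only squares of this form are $11^2$ and $20^2$. Both cases are excluded, so $V=\Alt(\F_q^2)$.
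\end{proof}

\subsection{Groups of shears}\label{ssec:shears}

For $g\in\F_q[v]$ write $[g]$ for the shear $(u,v)\mapsto(u+g(v),v)$. Let $\iota(u,v)=(v,u)$, and put
\[
  h=[f],\qquad H=R_0=\iota h,\qquad \nu(k)=[f(v+k)-f(v)].
\]
Then $R_k=H\nu(k)$. All $\nu(k)$ lie in the abelian group
\[
  N=\begin{cases}
  \{[g]:\deg g\le d-1\}&\text{if }d<p,\\
  \{[cv^2+c^2v+c']:c,c'\in\F_q\}&\text{if }p=2.
  \end{cases}
\]
Since $h$ commutes with $N$, the neighboring conjugates of $N$ are
\[
  M:=HNH^{-1}=\iota N\iota,\qquad M':=H^{-1}NH=h^{-1}Mh .
\]

\begin{lemma}\label{la:two}
If $3\le d<p$ and $q>11$, then $\|P_NP_M\|_0\le18/\sqrt q$.
\end{lemma}

\begin{proof}
Consider the flows $\alpha_j(s)=[sv^j]$ for $j=0,1,2$, and $\beta=\iota\alpha_1\iota$. The groups $\alpha_j(\F_q)$ lie in $N$, and $\beta(\F_q)$ lies in~$M$. Hence
\[
  P_NP_M=P_N\,(P_{\alpha_0}P_{\alpha_1}P_{\alpha_2}P_\beta)\,P_M .
\]
The map $\alpha_0(1)$ is a translation, $\alpha_1(\F_q)$ and $\beta(\F_q)$ generate $\mathrm{SL}_2(\F_q)$, and $\alpha_2(1)$ is not $\F_p$-affine because $p$ is odd. By Proposition~\ref{prop:alt} we can apply Corollary~\ref{cor:four}. The flow $\alpha_2$ has type $(2,1)$ and the others have type $(1,1)$, so the maximum there is~$3$.
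\end{proof}

We call the remaining cases of \eqref{hyp} \emph{quadratic}: either $d=2$ and $p$ is odd, or $p=2$ and $f=x^3$. In these cases the polynomial
\[
  B(s,v)=f(v+s)-f(v)-f(s)+f(0)
\]
is additive in each variable. It is a nonzero multiple of $sv$ in the first case and $sv^2+s^2v$ in the second. The groups $N$ and $M$ now consist of $\F_p$-affine maps, so a third round is needed. In the quadratic cases we use the flows
\[
  \tau(s)=[s],\qquad\alpha(s)=[B(s,v)],\qquad\beta=\iota\alpha\iota,\qquad\beta'=h^{-1}\beta h .
\]
We have $N=\tau(\F_q)\,\alpha(\F_q)$, $\beta(\F_q)\subset M$, and $\beta'(\F_q)\subset M'$.

\begin{lemma}\label{la:transitive}
In the quadratic cases with $q\ge2^{10}$, the group $L$ generated by $\alpha(\F_q)$ and $\beta(\F_q)$ is transitive on the nonzero vectors of~$\F_q^2$.
\end{lemma}

\begin{proof}
If $p$ is odd, then $L=\mathrm{SL}_2(\F_q)$. Let $p=2$. For $v\ne0$ we have $B(vs,v)=v^3(s+s^2)$, so the image of $B(\cdot,v)$ is $\{u:\Tr(u/v^3)=0\}$. Hence each set
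\[
  X(v,i)=\{(u,v):\Tr(u/v^3)=i\},\qquad v\in\F_q^\times,\ i\in\F_2,
\]
lies in a single orbit of~$L$. By symmetry, $(u,v)$ and $(u,v')$ are in the same orbit if $u\ne0$ and $\Tr((v+v')/u^3)=0$.

Let $v,v'$ be nonzero with $v^3\ne v'^3$, and let $i,i'\in\F_2$. We count the $u\in\F_q^\times$ with
\[
  \Tr(u/v^3)=i,\qquad\Tr(u/v'^3)=i',\qquad\Tr\big((v+v')/u^3\big)=0 .
\]
Expanding the three conditions in characters gives one trivial sum and seven sums to which \eqref{eq:weil2} applies. So the number of solutions is at least $(q-1-28\sqrt q)/8>0$. Therefore $X(v,i)$ and $X(v',i')$ lie in the same orbit. If $v^3=v'^3$, we pass through a third value with a different cube. Finally, $\beta(\F_q)$ moves each $(u,0)$ with $u\neq0$ off the line $v=0$.
\end{proof}

\begin{lemma}\label{la:three}
In the quadratic cases with $q\ge2^{10}$, we have $\|P_{M'}P_NP_M\|_0\le774/\sqrt q$.
\end{lemma}

\begin{proof}
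Since $P_N=P_\tau P_\alpha$, we have
\[
  P_{M'}P_NP_M=P_{M'}\,(P_{\beta'}P_\tau P_\alpha P_\beta)\,P_M .
\]
The map $\beta'(s)$ sends $(u,v)$ to $(u',v')$, where
\[
  v'=v+B(s,u+f(v)),\qquad u'=u+f(v)-f(v').
\]
For $s=1$ and $u=0$, the coordinate $v'$ is a polynomial of degree $2$ in $v$ if $p$ is odd, and it is $v+v^3+v^6$ if $p=2$. A polynomial of degree less than $q$ defines an $\F_p$-affine function only if all its nonconstant monomials have $p$-power degree. So $\beta'(1)$ is not $\F_p$-affine. By Lemma~\ref{la:transitive} and Proposition~\ref{prop:alt}, we can apply Corollary~\ref{cor:four}.

The flows $\tau,\alpha,\beta$ have type $(2,2)$. The polynomial $v'$ has degree at most $6$ in $(u,v)$ and at most $2$ in $s$, so $\beta'$ has type $(18,6)$. The maximum in Corollary~\ref{cor:four} is $37\sqrt{12}<129$.
\end{proof}

\section{Independence of Polynomial Feistel Ciphers}\label{sec:main}

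Put $E=q^{-1}\sum_{k\in\F_q}\nu(k)$. For $x\in\Omega_t$, the law of $\Enc_r(x)$ is $(HE)^r\delta_x$. Our main theorem will follow from the next estimate.

\begin{theorem}\label{thm:gap}
For all $r\ge1$ and $1\le t\le q^2-2$, we have
\[
  \|(HE)^r\|_0\le\big(C/\sqrt q\,\big)^{\lfloor(r-1)/2\rfloor}.
\]
\end{theorem}

We first compare $E$ with the projection~$P_N$.

\begin{lemma}\label{la:weil}
The operator $D=E-P_N$ has norm at most $\kappa:=(d-1)/\sqrt q$.
\end{lemma}

\begin{proof}
Decompose $\ell^2(\Omega_t)$ under the characters $\chi$ of~$N$. For trivial $\chi$ the operator $D$ vanishes, and otherwise it acts by the scalar $q^{-1}\sum_k\chi(\nu(k))$.

If $d<p$, then $(c_1,\dots,c_d)\mapsto[\sum_jc_jf^{(j)}/j!]$ is an isomorphism $\F_q^d\to N$. By Taylor's formula it sends $(k,k^2,\dots,k^d)$ to $\nu(k)$. If $p=2$, then $\nu(k)=[kv^2+k^2v+k^3]$ has parameters $(c,c')=(k,k^3)$. In both cases a nontrivial $\chi$ satisfies $\chi(\nu(k))=\psi(g(k))$, where the degree of $g$ is positive, at most $d$, and prime to~$p$. Now apply~\eqref{eq:weil1}.
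\end{proof}

Let $E_i$, $P_i$, $D_i$ be the conjugates $H^{1-i}(\,\cdot\,)H^{i-1}$ of $E$, $P_N$, $D$. Then
\begin{equation}\label{eq:product}
  (HE)^r=H^r\,E_r\cdots E_1,\qquad E_i=P_i+D_i .
\end{equation}
The conjugation $H^i(\,\cdot\,)H^{-i}$ takes $P_i$, $P_{i+1}$, $P_{i+2}$ to $P_M$, $P_N$, $P_{M'}$.

In the quadratic cases, Lemmas~\ref{la:three} and~\ref{la:weil} alone gain a factor of order $q^{-1/2}$ every three rounds. The following identities improve this to every two rounds.

\begin{lemma}\label{la:vanish}
In the quadratic cases, $D_{i+2}P_{i+1}P_i=0$ and $P_{i+2}P_{i+1}D_i=0$.
\end{lemma}

\begin{proof}
Since $\nu(k)=\alpha(k)\,\tau(f(k)-f(0))$, we have $EP_\tau=P_\alpha P_\tau=P_N$. Hence
\begin{equation}\label{eq:DP}
  DP_\tau=P_\tau D=0 .
\end{equation}
Let $Y=H\tau(\F_q)H^{-1}\subset M$. This is the group of translations of the second coordinate. Let $Y'=H^{-1}\tau(\F_q)H=h^{-1}Yh\subset M'$.

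The group $N$ consists of $\F_p$-affine maps, so it normalizes $T$, and $G=TN$ is a group. From $T=\tau(\F_q)Y$ and $\tau(\F_q)\subset N$ we get $P_NP_Y=P_YP_N=P_G$. If $y_c\in Y$ is the translation by $(0,c)$, then $h^{-1}y_ch=y_c\,\nu(c)^{-1}\in G$. As $h$ commutes with $N$, it therefore normalizes~$G$. So $Y'\subset G$, and conjugation by $h$ gives $P_{Y'}P_N=P_G$. It follows that
\[
  P_NP_M=P_GP_M=P_{Y'}P_GP_M,\qquad
  P_{M'}P_N=P_{M'}P_G=P_{M'}P_GP_Y .
\]
By \eqref{eq:DP} we have $(H^{-1}DH)P_{Y'}=0$ and $P_Y(HDH^{-1})=0$. Thus $(H^{-1}DH)P_NP_M=0$ and $P_{M'}P_N(HDH^{-1})=0$. These are the two claims, conjugated by~$H^i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Since $\|HE\|_0\le1$, we may assume that $q>C^2$ and that $r=2j+1$ with $j\ge1$. The conditions on $q$ in Lemmas~\ref{la:two} and~\ref{la:three} then hold in the respective cases.

Suppose that $3\le d<p$. We have $E_{i+1}E_i=P_{i+1}P_i+P_{i+1}D_i+D_{i+1}E_i$. Lemmas~\ref{la:two} and~\ref{la:weil} give
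\[
  \|E_{i+1}E_i\|_0\le\frac{18+2(d-1)}{\sqrt q}=\frac C{\sqrt q},
\]
and the claim follows from~\eqref{eq:product}.

In the quadratic cases, expand $E_r\cdots E_1$ into $2^r$ words whose $i$-th letter is $P_i$ or~$D_i$. Suppose that a word contains two adjacent letters $P$ and at least one letter~$D$. Then some run of at least two letters $P$ is adjacent to a letter $D$, and the word vanishes by Lemma~\ref{la:vanish}. Two kinds of words remain.

The first is the word $P_{2j+1}\cdots P_1$. As $P_i^2=P_i$, it is a product of the $j$ operators $P_{2i+1}P_{2i}P_{2i-1}$. By Lemma~\ref{la:three}, its norm is at most $(774/\sqrt q)^j$.

The second kind has no two adjacent letters~$P$. In such a word, each of the $j$ pairs of positions $(2i-1,2i)$ carries one or two letters $D$, and position $r$ carries either letter. As $\kappa\le2/\sqrt q\le1$, the norms of all these words add up to at most
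\[
  (1+\kappa)(2\kappa+\kappa^2)^j\le2\,(6/\sqrt q)^j .
\]
The claim follows because $774^j+2\cdot6^j\le800^j$.
\end{proof}

\begin{proof}[Proof of the main theorem]
Let $\pi$ be the uniform law on~$\Omega_t$. It is fixed by $HE$, and $\delta_x-\pi$ is a vector in $\ell^2_0(\Omega_t)$ of norm at most~$1$. By the Cauchy--Schwarz inequality,
\[
  \tfrac12\big\|(HE)^r\delta_x-\pi\big\|_{\ell^1}\le\tfrac12\,|\Omega_t|^{1/2}\,\|(HE)^r\|_0 .
\]
Since $|\Omega_t|\le q^{2t}$, Theorem~\ref{thm:gap} gives the first assertion. The second follows on taking logarithms.
\end{proof}

\section{Applications and Possible Extensions}\label{sec:appl}

\subsection{Adaptive queries}

Twice as many rounds give a small relative error at every point.

\begin{corollary}\label{cor:pointwise}
Put $\rho=q^{2t}(C/\sqrt q)^{\lfloor(r-1)/2\rfloor}$. For all $x,y\in\Omega_t$ we have
\[
  \Big|\,|\Omega_t|\cdot\Pr[\Enc_r(x)=y]-1\Big|\le\rho .
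\]
An algorithm that makes $t$ adaptive queries to a permutation and its inverse distinguishes $\Enc_r$ from a uniformly random permutation with advantage at most~$\rho$.
\end{corollary}

\begin{proof}
Each value of $(HE)^r(\delta_x-\pi)$ is bounded by $\|(HE)^r\|_0$, which gives the inequality. We may assume that the algorithm is deterministic and never asks a query whose answer it already knows. A possible transcript then determines a pair $x,y\in\Omega_t$, and it occurs exactly when the permutation maps $x$ to~$y$. So its probability under $\Enc_r$ is at least $1-\rho$ times its probability under a uniform permutation.
\end{proof}

\subsection{The full codebook}

We prove the corollary stated in the introduction. For $q>2$ every shear is an even permutation. Indeed, its order is odd if $p$ is odd, and if $p=2$ it acts on each line $v=\text{const}$ trivially or by $q/2$ transpositions. So $\Enc_r$ has the sign of $H^r$, and it is even when $r$ is even.

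Take $t=q^2-2$ and $x\in\Omega_t$. Then $g\mapsto g(x)$ is a bijection from $\Alt(\F_q^2)$ to~$\Omega_t$. The first assertion is now the main theorem. The second follows from Corollary~\ref{cor:pointwise} on choosing $r$ even with $\rho<1$.

\subsection{Lower bounds}

The law of $\Enc_r(x)$ is supported on at most $q^r$ points, while
\[
  |\Omega_t|=q^2(q^2-1)\cdots(q^2-t+1)\ge q^{2t}\exp(-t).
\]
So $\varepsilon$-almost $t$-wise independence requires $q^r\ge(1-\varepsilon)q^{2t}\exp(-t)$. For fixed $\varepsilon<1$ this means $r\ge(2-o(1))t$. We do not know the correct constant between $2$ and~$4$.

The power of $q$ in Theorem~\ref{thm:gap}, however, cannot be improved in general. Let $f=x^3$, $q\equiv1\pmod3$, and $t=1$, and put $S(c)=\sum_x\psi(cx^3)$. After two rounds the first coordinate is $u+f(v+k_1)$. So $\psi(cu)$ is an eigenfunction of the adjoint of $(HE)^2$, with eigenvalue $S(c)/q$. The equation $x^3=y^3$ has $3q-2$ solutions, whence $\sum_{c\ne0}|S(c)|^2=2q(q-1)$. It follows that $\|(HE)^{2j}\|_0\ge(2/q)^{j/2}$.

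\subsection{Other ciphers}\label{ssec:limits}

The proof uses that a Feistel round is a polynomial map with a polynomial inverse, both of low degree. This is also true of generalized Feistel networks with more branches, so Section~\ref{sec:flows} applies to them. One would still have to prove the analogues of the results in Section~\ref{sec:groups}. It is not true when $x\mapsto x^3$ or $x\mapsto x^{-1}$ is used directly as an S-box, as in the key-alternating version of MiMC and in AES, and our argument gives nothing for those ciphers. It also says nothing about round keys that are derived from a short master key.

\end{document}
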